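\documentclass[12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cHom}{\mathcal{H}om}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Div}{div}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremIntro}{Theorem}
\renewcommand{\thetheoremIntro}{\Alph{theoremIntro}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
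\newtheorem{setting}[theorem]{Setting}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Globally quasi-$F$-regular varieties are log Fano}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct boundary divisors from quasi-$F$-splittings of normal varieties which need not be $\Q$-Gorenstein. We prove that a globally quasi-$F$-regular variety is log Fano, for a boundary that preserves quasi-$F$-regularity. In particular, quasi-$F$-regular singularities are of klt type. We also show that quasi-$F^\infty$-split varieties are log Calabi--Yau up to an arbitrarily small error. The results hold in every dimension and every positive characteristic, and do not use resolution of singularities.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A Frobenius splitting of a normal variety $X$ is a section of $(1-p)K_X$, and so it defines a boundary. This is the starting point of the theorem of Schwede and Smith \cite{SS10}: $F$-split varieties are log Calabi--Yau, and globally $F$-regular varieties are log Fano. Their theorem brings these classes within the scope of birational geometry. It also reduces many questions about arbitrary normal rings to the log $\Q$-Gorenstein case treated by Hara and Watanabe \cite{HW02}.

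Quasi-$F$-splitting is a weaker condition, defined by Yobuko \cite{Yob19} using Witt vectors. It holds for many klt singularities and del Pezzo surfaces which are not $F$-split, as shown by Kawakami, Takamatsu, Tanaka, Witaszek, Yobuko and Yoshikawa \cite{KTTWYY1}. They asked whether a quasi-$F$-split variety $X$ carries a boundary $\Delta$ with $(X,\Delta)$ log canonical and $K_X+\Delta\sim_\Q 0$ \cite[after Proposition 3.14]{KTTWYY1}. Later, Tanaka, Witaszek and Yobuko \cite{TWY} introduced the iterated notions of quasi-$F^e$-splitting, quasi-$F^\infty$-splitting and quasi-$F$-regularity (see Definition \ref{def:qF}).

The earlier results known to us in this direction concern singularities whose log canonical divisor is already $\Q$-Cartier, at least numerically. In the $\Q$-Cartier case, quasi-$F$-regular implies klt \cite{KTTWYY3}. Sato, Takagi and Yoshikawa \cite{STY} proved that numerically $\Q$-Gorenstein quasi-$F^\infty$-split singularities are numerically log canonical. Baudin \cite{Bau26} treated quasi-$F^e$-split singularities under hypotheses on the Cartier index and on the existence of resolutions. In none of these results is it necessary to find a boundary.

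The purpose of this article is to construct boundaries. Our main result is the Schwede--Smith theorem for quasi-$F$-regularity. Throughout the introduction, $X$ is a normal integral scheme, projective over a domain $R$ essentially of finite type over a perfect field of characteristic $p>0$, and $\Delta$ is a $\Q$-divisor with $\lfloor\Delta\rfloor=0$. We do not assume that $K_X+\Delta$ is $\Q$-Cartier.

\begin{theoremIntro}[Theorem \ref{thm:regular} and Corollary \ref{cor:CY}]\label{A}
Suppose that $(X,\Delta)$ is globally $n$-quasi-$F$-regular.
\begin{enumerate}
\item There is a $\Q$-divisor $\Delta'\geq\Delta$ such that $-(K_X+\Delta')$ is ample and $(X,\Delta')$ is klt and globally $n$-quasi-$F$-regular.
\item There is a $\Q$-divisor $\Delta''\geq\Delta$ such that $K_X+\Delta''\sim_\Q0$ and $(X,\Delta'')$ is klt.
\end{enumerate}
\end{theoremIntro}

\noindent Thus the above question has a positive answer for globally quasi-$F$-regular varieties. Taking $X$ affine, we see that quasi-$F$-regular singularities are of klt type. The proof also shows that quasi-$F$-regularity can be tested by a single splitting, and hence that it is an open condition on every normal variety (Corollary \ref{cor:open}).

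For splittings we obtain an approximate statement. We write $A(v;X,\Gamma)$ for the log discrepancy of a divisor $v$ over $X$.

\begin{theoremIntro}[Theorem \ref{thm:split}]\label{B}
There is an ample effective Cartier divisor $H$, depending only on $X$ and $\Supp\Delta$, with the following property. If $(X,\Delta)$ is quasi-$F^e$-split, then there is a $\Q$-divisor $\Delta_e\geq\Delta$ such that
\[
K_X+\Delta_e\sim_\Q p^{-e}H
\qquad\text{and}\qquad
A(v;X,\Delta_e)>-2p^{-e}v(H)
\]
for every divisor $v$ over $X$.
\end{theoremIntro}

\noindent For a quasi-$F^\infty$-split pair we may let $e\to\infty$. Locally, this gives log canonicity in the asymptotic sense of \cite{BdFF}, with no hypothesis on $K_X$. Globally, it bounds the asymptotic base multiplicities of $-K_X$ by log discrepancies, which is a restriction even when $X$ is smooth (Corollary \ref{cor:asymptotic}).

Under a vanishing hypothesis, one quasi-$F$-splitting is enough, and the error can be removed along any finite set of divisors.

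\begin{theoremIntro}[Theorem \ref{thm:exact}]\label{C}
Suppose that $(R,\m)$ is local, that $X$ is quasi-$F$-split, and that
\[
H^{\dim X-1}_\m(X,\cO_X(p^jK_X))=0\quad\text{for all } j\geq0 .
\]
Then, given divisors $v_1,\dots,v_r$ over $X$, there is an effective $\Q$-divisor $\Gamma$ with $K_X+\Gamma\sim_\Q0$ and $A(v_i;X,\Gamma)\geq0$ for all $i$.
\end{theoremIntro}

\noindent The vanishing holds, for instance, if $X=\Spec R$ is divisorially Cohen--Macaulay in the sense of \cite{KTTWYY1}.

\begin{remark}
We do not settle the question of \cite{KTTWYY1} in full. The boundary in Theorem \ref{B} is only approximately log canonical, and the boundary in Theorem \ref{C} depends on the $v_i$. Moreover, a quasi-$F$-split variety need not be quasi-$F^\infty$-split \cite[Theorem B]{Bau26}.
\end{remark}

\subsection{Logarithmic expansions}
An $n$-quasi-$F^e$-splitting is a section of a twisted Witt canonical sheaf. This sheaf is an iterated extension of $n$ anti-pluricanonical sheaves. Only the image of the splitting in the last quotient is a well-defined anti-pluricanonical section, and nothing forces its divisor to be log canonical. We need to recover the other $n-1$ components, with a loss that does not grow with $n$ or $e$.

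Fix a separating transcendence basis $x_1,\dots,x_d$ of $K(X)$. Let $\delta_n$ be the de Rham--Witt form $\dlog[x_1]\cdots\dlog[x_d]$ of length $n$, and let $C$ be the Cartier operator.

\begin{theoremIntro}[Theorem \ref{thm:expansion}]\label{D}
Let $H$ be as in Setting \ref{setting:H}. For every $n$ and every $\Q$-divisor $D$ supported on $H$, each $\alpha\in H^0(X,W_n\omega_X(D))$ can be written as
\[
\alpha=\sum_{j=0}^{n-1}C^j([h_j]\delta_{j+1}),
\qquad h_j\in H^0\big(X,\cO_X(p^j(D+\tfrac12H))\big).
\]
\end{theoremIntro}

\noindent The forms $\delta_n$ are fixed by $C$ and have logarithmic poles along every divisor over $X$. So the functions $h_j$ control both the Frobenius stability of $\alpha$ and its poles on all birational models. A second step replaces the $h_j$ by a single function, whose divisor gives the boundary.

\subsection{Further directions}
Two cases of the original question remain. The first is to find one exactly log canonical boundary for a quasi-$F^\infty$-split variety that is not globally quasi-$F$-regular. The second is to remove the vanishing hypothesis from Theorem \ref{C}. We use it only to divide a volume form by all powers of $p$ (Lemma \ref{lem:divisible}), and such a division is impossible in Baudin's example.

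\medskip
\noindent\textbf{Overview.}
Section \ref{s:prelim} translates quasi-$F^e$-splittings into statements about rational Witt forms. Section \ref{s:expansion} proves Theorem \ref{D} and its one-function refinement. Theorems \ref{A} and \ref{B} are deduced in Section \ref{s:boundary}, and Theorem \ref{C} in Section \ref{s:exact}.

\section{Preliminaries}\label{s:prelim}

\subsection{Notation}
\begin{enumerate}
\item We fix a perfect field $k$ of characteristic $p>0$, a domain $R$ essentially of finite type over $k$, and a normal integral scheme $X$ projective over $R$. We put $K=K(X)$ and $d=\operatorname{trdeg}_kK$, and we assume $d\geq1$.
\item A \emph{divisor over $X$} is a prime divisor on a normal scheme proper and birational over $X$. We identify it with its valuation $v$. The valuation ring $\cO_v$ is a localisation of a smooth $k$-algebra.
\item We take $K_X=\Div(\eta)$ for a nonzero $\eta\in\Omega^d_K$. If $\Gamma$ is a $\Q$-divisor, possibly not effective, with $K_X+\Gamma$ $\Q$-Cartier, then
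\[
A(v;X,\Gamma)=1+\ord_v\eta-v(K_X+\Gamma).
\]
\item We write $\varphi$ for the Frobenius endomorphism of $W_n(K)$ and $[c]$ for Teichm\"uller lifts. For a $\Q$-divisor $D$, the sheaf $W_n\cO_X(D)$ consists of the vectors $(a_i)$ with $a_i\in\cO_X(p^iD)$ \cite{Tan22}.
\item If $(R,\m)$ is local, then $H^i_\m(X,-)=H^iR\Gamma_\m R\Gamma(X,-)$.
\end{enumerate}

\subsection{Witt forms of top degree}
Let $S$ be a localisation of a smooth $k$-domain, with fraction field $K$. We recall some facts on the de Rham--Witt complex from \cite[Chapter I]{Ill79}. It has operators $F$, $V$, $d$ and a restriction map $\rho$, with $FV=VF=p$ and $FdV=d$. There is an injection $\underline p\colon W_n\Omega^d_S\to W_{n+1}\Omega^d_S$ with $\underline p\rho=p$, and the sequence
\begin{equation}\label{eq:exact}
0\to W_n\Omega^d_S\xrightarrow{\underline p}W_{n+1}\Omega^d_S\xrightarrow{F^n}\Omega^d_S\to0
\end{equation}
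is exact. In degree $d$ the map $F$ is surjective. The Cartier operator is the surjective endomorphism $C$ of $W_n\Omega^d_S$ defined by $CF=\rho$. It satisfies $FC=\rho$, $V=\underline pC$ and $C(\varphi(a)\alpha)=aC(\alpha)$.

We regard $\underline p$ as an inclusion and set
\[
W_\infty\Omega^d_S=\bigcup_nW_n\Omega^d_S\subseteq W_\infty\Omega^d_K .
\]
In particular, $\eta$ is an element of every $W_n\Omega^d_K$. The maps $F$ and $C$ induce endomorphisms of $W_\infty\Omega^d_S$, and
\begin{equation}\label{eq:rules}
\begin{gathered}
FC=CF=p,\qquad \Ker F^n=W_n\Omega^d_S,\\
F([c]\alpha)=[c]^pF\alpha,\qquad C([c]^p\alpha)=[c]C\alpha .
\end{gathered}
\end{equation}

For $x_1,\dots,x_d\in K^\times$, put $\delta_n=\dlog[x_1]\cdots\dlog[x_d]\in W_n\Omega^d_K$. Since $F\delta_{n+1}=\rho\delta_{n+1}=\delta_n$, we have
\begin{equation}\label{eq:delta}
C\delta_n=\delta_n\qquad\text{and}\qquad p\delta_{n+1}=\delta_n .
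\end{equation}

\begin{definition}
For a divisor $v$ over $X$ and $b\in\Q$, let $\Lambda_v(b)$ be the group of those $\alpha\in W_\infty\Omega^d_K$ such that $a\alpha\in W_\infty\Omega^d_{\cO_v}$ for every Witt vector $a=(a_i)$ with $v(a_i)\geq p^ib$ for all $i$.
\end{definition}

\begin{lemma}\label{lem:lattice}
The groups $\Lambda_v(b)$ increase with $b$ and exhaust $W_\infty\Omega^d_K$. Moreover, the following hold.
\begin{enumerate}
\item $[g]\Lambda_v(b)=\Lambda_v(b-v(g))$ for $g\in K^\times$, and $C\Lambda_v(pb)\subseteq\Lambda_v(b)$.
\item A form $s\in\Omega^d_K$ lies in $\Lambda_v(b)$ if and only if $1+\ord_vs>-b$.
\item If $\alpha\in\Lambda_v(b)\cap W_{j+1}\Omega^d_K$, then $F^j\alpha\in\Lambda_v(p^jb)$.
\item $\delta_n\in\Lambda_v(b)$ for every $b>0$. If $v(x_i)=0$ for all $i$, then $\delta_n\in\Lambda_v(0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a form \emph{regular} if it lies in $W_\infty\Omega^d_{\cO_v}=\Lambda_v(0)$, and let $t$ be a uniformiser. Monotonicity is clear, and (1) follows from the definition and $aC\alpha=C(\varphi(a)\alpha)$. Every form becomes regular after multiplication by a power of $[t]$, so the $\Lambda_v(b)$ exhaust. In (2), both conditions say that $\ord_vs+\lceil b\rceil\geq0$.

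For (3), let $v(c)\geq p^jb$ and put $s=cF^j\alpha\in\Omega^d_K$. For every $u\in\cO_v$, the form
\[
C^j(us)=V^j(ucF^j\alpha)=V^j[uc]\cdot\alpha
\]
is regular. Choose units $u_2,\dots,u_d$ such that $dt,du_2,\dots,du_d$ is a basis of $\Omega^1_{\cO_v}$. If $s$ had a pole, then some $us$ would equal $\dlog t\,\dlog u_2\cdots\dlog u_d$, which is fixed by $C$ and is not regular. Hence $s$ is regular.

For (4), write each $x_i$ as a power of $t$ times a unit. Then $\delta_n=\delta'+\dlog[t]\cdot\delta''$ with $\delta'$ and $\delta''$ defined over $\cO_v$, and $\delta''=0$ if all $v(x_i)$ vanish. If $v(a_i)>0$, then $V^i[a_i]\cdot\dlog[t]=V^i([a_i/t]\,d[t])$ is defined over $\cO_v$. As $a=\sum_iV^i[a_i]$, the claim follows.
\end{proof}

\subsection{Quasi-$F^e$-splittings}
Let $W_n\omega_X$ be the dualising sheaf of $W_nX$; it is $S_2$. On the regular locus it is identified with $W_n\Omega^d_X$ by Ekedahl's theorem \cite[I, Theorem 4.1]{Eke84}. Under this identification, $\underline p$ and $C$ are the traces of restriction and of Frobenius (see also \cite[Section 3]{Bau26}). For a $\Q$-divisor $D=\sum b_PP$, set
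\[
W_n\omega_X(D)=\cHom_{W_n\cO_X}(W_n\cO_X(-D),W_n\omega_X),
\qquad M_n(D)=H^0(X,W_n\omega_X(D)).
\]
This sheaf is determined in codimension one, so
\[
M_n(D)=W_n\Omega^d_K\cap\bigcap_P\Lambda_{\ord_P}(b_P),
\]
where $P$ runs over all prime divisors on $X$. We put $M_\infty(D)=\bigcup_nM_n(D)$.

\begin{definition}[\cite{TWY}]\label{def:qF}
Let $\Delta$ be a $\Q$-divisor and let $n,e\geq1$.
\begin{enumerate}
\item The pair $(X,\Delta)$ is \emph{$n$-quasi-$F^e$-split} if $\lfloor\Delta\rfloor=0$ and the natural map
\[
W_n\cO_X(\Delta)\to\cO_X\hookrightarrow W_n\omega_X(-K_X)
\]
factors $W_n\cO_X$-linearly through $\varphi^e\colon W_n\cO_X(\Delta)\to F^e_*W_n\cO_X(p^e\Delta)$. It is \emph{quasi-$F^e$-split} if this holds for some $n$, and \emph{quasi-$F^\infty$-split} if it is quasi-$F^e$-split for every $e$.
\item The pair is \emph{globally $n$-quasi-$F$-regular} if, for every effective Weil divisor $E$, there is a rational $\varepsilon>0$ such that $(X,\Delta+\varepsilon E)$ is $n$-quasi-$F^e$-split for every $e$. It is \emph{globally quasi-$F$-regular} if this holds for some $n$. For affine $X$ we omit the word ``globally''.
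\end{enumerate}
\end{definition}

\noindent For $e=1$, condition (1) is the quasi-$F$-splitting of \cite{Yob19,KTTWYY1}.

\begin{lemma}\label{lem:criterion}
Suppose that $\lfloor\Delta\rfloor=0$. Then $(X,\Delta)$ is $n$-quasi-$F^e$-split if and only if
\[
\eta\in C^eM_n(-p^e(K_X+\Delta)).
\]
\end{lemma}

\begin{proof}
We may work on the regular locus and twist by $W_n\cO_X(K_X)$. The natural map becomes multiplication by $\eta$. By duality for Frobenius, the homomorphisms
\[
F^e_*W_n\cO_X(p^e(K_X+\Delta))\to W_n\omega_X
\]
are the maps $a\mapsto C^e(a\alpha)$ with $\alpha\in M_n(-p^e(K_X+\Delta))$. The composite of such a map with $\varphi^e$ is multiplication by $C^e\alpha$.
\end{proof}

\noindent In particular, the condition is preserved when $n$ is increased, or when $\Delta$ is replaced by a smaller effective $\Q$-divisor.

\section{Logarithmic expansions}\label{s:expansion}

\subsection{Introduction}
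The idea behind Theorem \ref{D} is as follows. By \eqref{eq:rules} and \eqref{eq:delta},
\begin{equation}\label{eq:lift}
F^j\big(C^j([h]\delta_{j+1})\big)=h\delta_1 .
\end{equation}
So we have an explicit way to lift forms along the surjection in \eqref{eq:exact}. We expand $\alpha$ by repeatedly subtracting the lift of its last component. Each subtraction introduces new poles. However, $C^j$ divides these poles by $p^j$, so their total is bounded by a geometric series. This uniformity in $n$ is analogous to that of quasi-test elements in \cite{KTTWYY3}.

For the rest of the article we work in the following setting.

\begin{setting}\label{setting:H}
Fix a separating transcendence basis $x_1,\dots,x_d$ of $K/k$. Define $\delta_n$ using this basis, and take $\eta=\delta_1$. Let $H$ be an ample effective Cartier divisor, with reduced support $B$, such that
\begin{enumerate}
\item $B$ contains the singular locus of $X$ and $\Supp K_X$,
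\item $H\geq\pm\Div(x_i)$ for all $i$, and
\item $H\geq4(K_X+2B)$.
\end{enumerate}
When a pair $(X,\Delta)$ is given, we also require $\Supp\Delta\subseteq B$.
\end{setting}

\noindent To find $H$, choose an ample effective Cartier divisor containing all the relevant closed subsets, and take a large multiple. By (2), we have $|v(x_i)|\leq v(H)$ for every divisor $v$ over $X$. Hence Lemma \ref{lem:lattice}(4) gives
\begin{equation}\label{eq:logpoles}
\delta_n\in\Lambda_v(\varepsilon v(H))\qquad\text{for all $v$ and all rational }\varepsilon>0 .
\end{equation}

\subsection{The expansion}

\begin{theorem}\label{thm:expansion}
Let $D$ be a $\Q$-divisor supported on $B$, and let $\alpha\in M_n(D)$. Then
\[
\alpha=\sum_{j=0}^{n-1}C^j([h_j]\delta_{j+1})
\]
for some $h_j\in H^0(X,\cO_X(p^j(D+\frac12H)))$.
\end{theorem}

\begin{proof}
Put $G=\frac14H$, $D_n=D$, and $D_j=D_{j+1}+p^{-j}G$ for $0\leq j<n$. Then $D_j\leq D+\frac12H$ for all $j$. Starting with $\alpha_n=\alpha$, we construct $\alpha_j\in M_j(D_j)$ by descending induction.

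Given $\alpha_{j+1}$, write $F^j\alpha_{j+1}=h_j\eta$. If $h_j\neq0$, then Lemma \ref{lem:lattice}(2)(3) gives
\[
\Div(h_j)\geq-K_X-\lceil p^jD_{j+1}\rceil\geq-K_X-B-p^jD_{j+1}\geq B-p^jD_j .
\]
Here we used that $D_{j+1}$ is supported on $B$ and that $G\geq K_X+2B$. In particular, $h_j$ lies in the required space. Since $\delta_{j+1}\in M_{j+1}(B)$, Lemma \ref{lem:lattice}(1) shows that $[h_j]\delta_{j+1}\in M_{j+1}(p^jD_j)$. Thus
\[
\alpha_j:=\alpha_{j+1}-C^j([h_j]\delta_{j+1})\in M_{j+1}(D_j).
\]
By \eqref{eq:lift} we have $F^j\alpha_j=0$, so $\alpha_j\in M_j(D_j)$. The process ends with $\alpha_0=0$.
\end{proof}

\subsection{Reduction to one function}
To obtain a divisor rather than a linear system, we combine the $h_j$ into one function. We label each $h_j$ by a power of $x:=x_1$, in such a way that the Cartier operator can separate the terms again. The following lemma eliminates the mixed terms.

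\begin{lemma}\label{lem:monomial}
If $w$ is a nonzero integer, then $C^r([x]^w\delta_n)=0$ for $r\gg0$.
\end{lemma}

\begin{proof}
Since $C([x]^{pw}\delta_n)=[x]^w\delta_n$, we may assume that $p\nmid w$. Then $[x]^w\delta_n=d\beta$, where
\[
\beta=w^{-1}[x]^w\dlog[x_2]\cdots\dlog[x_d]\in W_n\Omega^{d-1}_K .
\]
Hence $C^nd\beta=C^nF^ndV^n\beta=\rho^ndV^n\beta=0$.
\end{proof}

\begin{proposition}\label{prop:one}
Let $D$ be a $\Q$-divisor supported on $B$, and let $\alpha\in M_n(D)$ be nonzero. Then there are an integer $N\geq0$, a function $g\in K^\times$, and a polynomial $P\in\Z[T]$ such that
\[
\alpha=C^N\big([g]\,P([x]^{-1})\,\delta_n\big),\qquad
\Div(g)\geq-p^N(D+H),\qquad \deg P\leq\tfrac12p^N .
\]
\end{proposition}

\begin{proof}
Take the $h_j$ from Theorem \ref{thm:expansion}. For $0\leq j<n$, put
\[
M=p^{n-1},\qquad u_j=(M+1)^j,\qquad g_j=h_j^{p^{n-1-j}} .
\]
Thus $g_j\in H^0(X,\cO_X(M(D+\frac12H)))$. For a large integer $r$ and $q=p^r$, set
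\[
f=\sum_jx^{u_j}g_j^q,\qquad g=f^M,\qquad P(T)=\sum_jp^{n-1-j}T^{Mu_j},\qquad N=r+2(n-1).
\]

If two Witt vectors are congruent modulo the image of $V^i$, with $i\geq1$, then their $p$-th powers are congruent modulo the image of $V^{i+1}$. Hence $[g]=(\sum_j[x]^{u_j}[g_j]^q)^M$ in $W_n(K)$. By the multinomial theorem,
\begin{equation}\label{eq:multinomial}
C^r\big([g]P([x]^{-1})\delta_n\big)
=\sum_{j}\sum_{|m|=M}p^{n-1-j}\binom Mm\Big[\prod_ig_i^{m_i}\Big]\,C^r\big([x]^{w(m,j)}\delta_n\big).
\end{equation}
Here $m=(m_0,\dots,m_{n-1})\in\Z^n_{\geq0}$ and $w(m,j)=\sum_im_iu_i-Mu_j$.

By uniqueness of expansions in base $M+1$, we have $w(m,j)=0$ if and only if $m_j=M$. There are finitely many integers $w(m,j)$, and they do not depend on $r$. So, for $r\gg0$, Lemma \ref{lem:monomial} and \eqref{eq:delta} reduce \eqref{eq:multinomial} to
\[
\sum_jp^{n-1-j}[g_j]^M\delta_n=\sum_j[h_j]^{p^{2(n-1)-j}}\delta_{j+1}.
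\]
Applying $C^{2(n-1)}$ gives $\sum_jC^j([h_j]\delta_{j+1})=\alpha$. In particular, $g\neq0$.

Finally, $p^N=qM^2$, so $\deg P=Mu_{n-1}\leq\frac12p^N$ for $r\gg0$. As $\Div(x)\geq-H$, we obtain
\[
\Div(g)\geq-p^N(D+\tfrac12H)-Mu_{n-1}H\geq-p^N(D+H).\qedhere
\]
\end{proof}

\subsection{Stable forms}

\begin{definition}
For a $\Q$-divisor $D$ on $X$, the group of \emph{stable forms} is
\[
\cS_n(D)=\bigcap_{m\geq0}C^mM_n(p^mD).
\]
\end{definition}

\noindent It increases with $D$. By \eqref{eq:rules}, \eqref{eq:delta}, \eqref{eq:logpoles} and Lemma \ref{lem:lattice}(1), we have
\begin{equation}\label{eq:stable}
[g]\cS_n(D)=\cS_n(D-\Div(g)),\qquad C\cS_n(pD)\subseteq\cS_n(D),\qquad \delta_n\in\cS_n(\varepsilon H)
\end{equation}
for $g\in K^\times$ and $\varepsilon>0$. Theorem \ref{thm:expansion} therefore gives
\begin{equation}\label{eq:test}
M_n(D)\subseteq\cS_n(D+H)\qquad\text{if }\Supp D\subseteq B.
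\end{equation}

The next lemma says that $\delta_n$ stays stable after a small perturbation in any direction.

\begin{lemma}\label{lem:perturb}
For every effective Weil divisor $E$ on $X$, there is a rational $\varepsilon>0$ such that $\delta_n\in\cS_n(\frac12H-\varepsilon E)$.
\end{lemma}

\begin{proof}
The open set $X\setminus B$ is affine and regular; write it as $\Spec S$. We claim that
\begin{equation}\label{eq:regularring}
W_n\Omega^d_S=\bigcup_{m}C^m([c]W_n\Omega^d_S)\qquad\text{for every nonzero }c\in S .
\end{equation}
The union is increasing because $C$ is surjective. For $n=1$, the claim is the strong $F$-regularity of $S$. In general, let $\beta\in W_n\Omega^d_S$. By the case $n=1$ and \eqref{eq:exact}, we can write
\[
F^{n-1}\beta=C^m(c^{p^{n-1}}F^{n-1}\beta')
\]
with $\beta'\in W_n\Omega^d_S$. Then $\beta-C^m([c]\beta')\in W_{n-1}\Omega^d_S$, and \eqref{eq:regularring} follows by induction.

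Now choose $c$ with $\Div(c)\geq E$ on $\Spec S$, and write $\delta_n=C^m([c]\beta)$ with $\beta\in W_n\Omega^d_S$. For $l\gg0$, we have $\beta\in M_n(lH)$ and $\Div(c)\geq E-lH$ on $X$. By \eqref{eq:test} and \eqref{eq:stable},
\[
[c]\beta\in\cS_n((2l+1)H-E).
\]
Since $C\delta_n=\delta_n$, the equality $\delta_n=C^m([c]\beta)$ persists when $m$ is increased. So we may assume that $p^m\geq2(2l+1)$, and then $\varepsilon=p^{-m}$ works.
\end{proof}

\section{Construction of boundaries}\label{s:boundary}

\subsection{The divisor attached to a splitting}

\begin{proposition}\label{prop:boundary}
Suppose that $(X,\Delta)$ is $n$-quasi-$F^e$-split, with $\Supp\Delta\subseteq B$. Then there is a $\Q$-divisor $\Gamma$ with the following properties.
\begin{enumerate}
\item $\Gamma\geq\Delta-2p^{-e}H$ and $K_X+\Gamma\sim_\Q-p^{-e}H$.
\item $A(v;X,\Gamma)>0$ for every divisor $v$ over $X$.
\item For every effective Weil divisor $E$, there is a rational $\varepsilon>0$ such that $\eta\in\cS_n(-(K_X+\Gamma+\varepsilon E))$.
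\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{lem:criterion}, we have $\eta=C^e\alpha$ for some $\alpha\in M_n(-p^e(K_X+\Delta))$. Proposition \ref{prop:one} gives
\begin{equation}\label{eq:certificate}
\eta=C^{N+e}([g]\gamma),\qquad\gamma=P([x]^{-1})\delta_n,
\end{equation}
where $\Div(g)\geq p^{N+e}(K_X+\Delta)-p^NH$. Define $\Gamma$ by
\[
K_X+\Gamma=p^{-N-e}\big(\Div(g)-p^NH\big).
\]
Then (1) holds.

The form $\gamma$ is an integral combination of the forms $[x]^{-w}\delta_n$ with $0\leq w\leq\frac12p^N$. Let $v$ be a divisor over $X$. As $v(x)\leq v(H)$, it follows from \eqref{eq:logpoles} that $\gamma\in\Lambda_v(p^Nv(H))$. By \eqref{eq:certificate} and Lemma \ref{lem:lattice}(1),
\[
\eta\in\Lambda_v\big(p^{-N-e}(p^Nv(H)-v(g))\big)=\Lambda_v(-v(K_X+\Gamma)).
\]
By Lemma \ref{lem:lattice}(2), this means that $1+\ord_v\eta>v(K_X+\Gamma)$, which is (2).

For (3), Lemma \ref{lem:perturb} provides $\varepsilon'>0$ with $\delta_n\in\cS_n(\frac12H-\varepsilon'E)$. As $\Div(x)\leq H$, we get $\gamma\in\cS_n(p^NH-\varepsilon'E)$ from \eqref{eq:stable}. Then \eqref{eq:certificate} and \eqref{eq:stable} give (3) with $\varepsilon=p^{-N-e}\varepsilon'$.
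\end{proof}

\subsection{Quasi-$F^e$-split pairs}

\begin{theorem}\label{thm:split}
If $(X,\Delta)$ is quasi-$F^e$-split, then there is a $\Q$-divisor $\Delta_e\geq\Delta$ such that $K_X+\Delta_e\sim_\Q p^{-e}H$ and
\[
A(v;X,\Delta_e)>-2p^{-e}v(H)
\]
for every divisor $v$ over $X$.
\end{theorem}

\begin{proof}
Take $\Delta_e=\Gamma+2p^{-e}H$, with $\Gamma$ as in Proposition \ref{prop:boundary}.
\end{proof}

For a pseudo-effective $\Q$-Cartier $\Q$-divisor $L$, let
\[
\sigma_v(L)=\lim_{\varepsilon\to0^+}\inf\{v(D)\mid 0\leq D\sim_\Q L+\varepsilon H\}
\]
be its asymptotic multiplicity along $v$.

\begin{corollary}\label{cor:asymptotic}
Suppose that $(X,\Delta)$ is quasi-$F^\infty$-split, and let $v$ be a divisor over $X$.
\begin{enumerate}
\item We have $\sup_{\Delta'}A(v;X,\Delta')\geq0$, where $\Delta'$ runs over the $\Q$-divisors $\Delta'\geq\Delta$ such that $K_X+\Delta'$ is $\Q$-Cartier.
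\item If $K_X+\Delta$ is $\Q$-Cartier, then $-(K_X+\Delta)$ is pseudo-effective and
\[
0\leq\sigma_v(-(K_X+\Delta))\leq A(v;X,\Delta).
\]
In particular, $(X,\Delta)$ is log canonical.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), let $e\to\infty$ in Theorem \ref{thm:split}. For (2), the $\Q$-divisor $\Delta_e-\Delta$ is effective and $\Q$-linearly equivalent to $-(K_X+\Delta)+p^{-e}H$. Moreover,
\[
v(\Delta_e-\Delta)=A(v;X,\Delta)-A(v;X,\Delta_e)<A(v;X,\Delta)+2p^{-e}v(H).
\]
Now let $e\to\infty$ again.
\end{proof}

\noindent The log canonicity in (2) is due to Sato, Takagi and Yoshikawa \cite[Theorem A]{STY}, who prove it for all $F$-finite normal domains. The bound on $\sigma_v$ says that $(X,\Delta)$ is potentially log canonical in the sense of \cite{CP16}.

\subsection{Proof of Theorem \ref{A}}

\begin{theorem}\label{thm:regular}
Let $\Delta$ be a $\Q$-divisor supported on $B$ with $\lfloor\Delta\rfloor=0$, and let $n\geq1$. The following are equivalent.
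\begin{enumerate}
\item $(X,\Delta)$ is globally $n$-quasi-$F$-regular.
\item $(X,\Delta+2p^{-e}H)$ is $n$-quasi-$F^e$-split for some $e\geq1$.
\item There is a $\Q$-divisor $\Delta'\geq\Delta$ such that $(X,\Delta')$ is klt and globally $n$-quasi-$F$-regular, and $-(K_X+\Delta')\sim_\Q\lambda H$ for some rational $\lambda>0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Clearly (3) implies (1). To see that (1) implies (2), apply the definition to $E=H$ and take $e\gg0$.

Assume (2). Apply Proposition \ref{prop:boundary} to $(X,\Delta+2p^{-e}H)$, and put $\Delta'=\Gamma$. By parts (1) and (2) of that proposition, $\Delta'\geq\Delta$, the pair $(X,\Delta')$ is klt, and $-(K_X+\Delta')\sim_\Q p^{-e}H$. In particular, $\lfloor\Delta'\rfloor=0$.

Given an effective Weil divisor $E$, take $\varepsilon$ as in part (3) of the proposition, and decrease it so that $\lfloor\Delta'+\varepsilon E\rfloor=0$. By Lemma \ref{lem:criterion}, the pair $(X,\Delta'+\varepsilon E)$ is $n$-quasi-$F^{e'}$-split for every $e'$.
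\end{proof}

To pass from a log Fano boundary to a log Calabi--Yau one, we need a substitute for Bertini's theorem.

\begin{corollary}\label{cor:CY}
If $(X,\Delta)$ is globally quasi-$F$-regular, then there is a $\Q$-divisor $\Delta''\geq\Delta$ such that $(X,\Delta'')$ is klt and $K_X+\Delta''\sim_\Q0$.
\end{corollary}

\begin{proof}
Take $\Delta'$ and $\lambda$ as in Theorem \ref{thm:regular}(3), and abbreviate $A(v)=A(v;X,\Delta')>0$. Choose $m$ such that $\cO_X(mH)$ is globally generated, and a minimal set $y_0,\dots,y_r\in K$ of generating sections.

The $y_j$ are linearly independent over $\bigcap_sK^{p^s}$, since this field is the algebraic closure of $k$ in $K$ and so consists of regular functions. Hence they are linearly independent over $K^q$ for some $q=p^s$. Every $p^{-s}$-linear map $\Omega^d_K\to\Omega^d_K$ has the form $C^s(z\cdot-)$. So there is $z\in K^\times$ with $C^s(zy_0\eta)=\eta$ and $C^s(zy_j\eta)=0$ for $j>0$.

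Let $Q$ be a power of $p$. For $t\in\F_Q$, put $y(t)=\sum_jt^jy_j\in K\cdot\F_Q$. Then $C^s(zy(t)\eta)=\eta$. Let $v$ be a divisor over $X$, and extend it to the unramified extension $K\cdot\F_Q$. Lemma \ref{lem:lattice}(1)(2), applied to this field, gives
\[
v(y(t))\leq(q-1)(1+\ord_v\eta)-v(z).
\]
Fix an effective Cartier divisor $E\geq(q-1)(K_X+\Delta')-\Div(z)+mH$. For some $\varepsilon>0$, the pair $(X,\Delta'+\varepsilon E)$ is quasi-$F^\infty$-split. It is then log canonical by Corollary \ref{cor:asymptotic}, so $\varepsilon v(E)\leq A(v)$. Therefore
\[
0\leq v(y(t))+mv(H)\leq(q-1)A(v)+v(E)\leq cA(v),
\]
where $c=q-1+\varepsilon^{-1}$ is independent of $Q$, $t$ and $v$.

By the Vandermonde determinant, any $r+1$ of the $y(t)$ span all the $y_j$. Thus $v(y(t))+mv(H)$ is nonzero for at most $r$ values of $t$. The product $h=\prod_{t\in\F_Q}y(t)$ is a nonzero element of $H^0(X,\cO_X(QmH))$. The effective divisor $D=\Div(h)+QmH$ satisfies $v(D)\leq rcA(v)$ for all $v$. Hence
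\[
\Delta''=\Delta'+\frac{\lambda}{Qm}D
\]
has the required properties as soon as $Qm>\lambda rc$.
\end{proof}

\subsection{Applications}

\begin{corollary}\label{cor:open}
Suppose that $X$ is affine and $\lfloor\Delta\rfloor=0$. The set of points at which the localisation of $(X,\Delta)$ is quasi-$F$-regular is open. If this set is all of $X$, then $(X,\Delta)$ is quasi-$F$-regular.
\end{corollary}

\begin{proof}
Setting \ref{setting:H} is preserved by localisation. Let $U_{n,e}$ be the set of points at which $(X,\Delta+2p^{-e}H)$ is $n$-quasi-$F^e$-split. By Lemma \ref{lem:criterion}, this asks that $\eta$ lie in the stalk of a fixed coherent submodule of $W_n\Omega^d_K$. So $U_{n,e}$ is open, and the splitting exists on each of its affine open subsets. By Theorem \ref{thm:regular}, the set in question is $\bigcup_{n,e}U_{n,e}$.

By the same theorem, each affine open subset of $U_{n,e}$ is $n$-quasi-$F$-regular. It therefore lies in $U_{n',e'}$ for all $n'\geq n$ and $e'\gg0$. If the $U_{n,e}$ cover $X$, quasi-compactness gives $X=U_{n',e'}$ for some $n'$ and $e'$. We conclude by Theorem \ref{thm:regular}.
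\end{proof}

\begin{corollary}
Let $X$ be a normal three-dimensional variety over $k$, and suppose that $p>5$.
\begin{enumerate}
\item If $X$ is affine and quasi-$F$-regular, then $X$ is Cohen--Macaulay.
\item If $k$ is finite and $X$ is projective, geometrically connected and globally quasi-$F$-regular, then $\#X(k)\equiv1\pmod{\#k}$.
\end{enumerate}
\end{corollary}

\begin{proof}
For $p>5$, threefolds underlying klt pairs are Cohen--Macaulay \cite{ABL}, and the congruence holds for geometrically connected klt log Fano threefolds \cite{GNT}. Apply Theorem \ref{thm:regular}.
\end{proof}

\section{Quasi-$F$-split varieties}\label{s:exact}

In this section we prove Theorem \ref{C}. Put $L=-K_X$. The error in Theorem \ref{thm:expansion} arises because the forms $\delta_{j+1}$, which satisfy $p^j\delta_{j+1}=\eta$, need not lie in $M_\infty(L)$. We replace them by forms that do.

\subsection{Dividing the volume form}
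The argument below is of the same kind as those deducing quasi-$F^\infty$-splitting from quasi-$F$-splitting in \cite[Theorem H]{KTTWYY3} and \cite[Section 4]{Bau26}.

\begin{lemma}\label{lem:divisible}
Under the hypotheses of Theorem \ref{C}, there are $\gamma_j\in M_\infty(L)$ with $p^j\gamma_j=\eta$ for all $j\geq0$.
\end{lemma}

\begin{proof}
Place the dualising complexes so that their lowest cohomology is in degree zero. Apply $R\Hom(-,W_{n+1}\omega^\bullet_X)$ to
\[
0\to F_*W_n\cO_X(p^{j+1}K_X)\xrightarrow{V}W_{n+1}\cO_X(p^jK_X)\to\cO_X(p^jK_X)\to0 .
\]
Since $V(a)\alpha=C(aF\alpha)$, the dual of $V$ is $F$. We obtain an exact sequence
\[
M_{n+1}(p^jL)\xrightarrow{F}M_n(p^{j+1}L)\to\Ext^1_{\cO_X}(\cO_X(p^jK_X),\omega_X^\bullet).
\]
By Grothendieck duality and local duality, the completion of the last term is Matlis dual to $H^{\dim X-1}_\m(X,\cO_X(p^jK_X))=0$. Thus $F\colon M_\infty(p^jL)\to M_\infty(p^{j+1}L)$ is surjective for all $j\geq0$.

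Next we show that $C\colon M_\infty(pL)\to M_\infty(L)$ is surjective. By Lemma \ref{lem:criterion}, $\eta=C\sigma$ for some $\sigma\in M_\infty(pL)$. Let $\alpha\in M_{j+1}(L)$, and write $F^j\alpha=h\eta$ with $h\in H^0(X,\cO_X((p^j-1)L))$. Then $[h]^p\sigma\in M_\infty(p^{j+1}L)$, so $[h]^p\sigma=F^j\tau$ for some $\tau\in M_\infty(pL)$. We have $F^j(\alpha-C\tau)=0$, that is, $\alpha-C\tau\in M_j(L)$. Surjectivity follows by induction on $j$.

Hence $p=CF$ is surjective on $M_\infty(L)$, which contains $\eta$.
\end{proof}

\subsection{Proof of Theorem \ref{C}}
By Lemma \ref{lem:divisible}, it is enough to prove the following.

\begin{theorem}\label{thm:exact}
Suppose that there are $\gamma_j\in M_\infty(L)$ with $p^j\gamma_j=\eta$ for all $j\geq0$. Then, given divisors $v_1,\dots,v_r$ over $X$, there is an effective $\Q$-divisor $\Gamma$ with $K_X+\Gamma\sim_\Q0$ and $A(v_i;X,\Gamma)\geq0$ for all $i$.
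\end{theorem}

\begin{proof}
\textbf{Step 1: an expansion without error.} Let $s\geq0$. We claim that every $\alpha\in M_\infty(p^sL)$ is a finite sum
\begin{equation}\label{eq:noerror}
\alpha=\sum_{j\geq0}C^j([h_j]\gamma_j),\qquad h_j\in H^0\big(X,\cO_X((p^{j+s}-1)L)\big).
\end{equation}
Indeed, if $\alpha\in M_{j+1}(p^sL)$, then $F^j\alpha=h_j\eta$ with $h_j$ as stated. The form $C^j([h_j]\gamma_j)$ lies in $M_\infty(p^sL)$ and has the same image under $F^j$. So the difference lies in $M_j(p^sL)$, and we conclude by induction.

\medskip
\noindent\textbf{Step 2: one divisor.} Fix a divisor $v$ over $X$, and set
\[
\beta(\alpha)=\inf\{b\mid\alpha\in\Lambda_v(b)\},\qquad
a=\beta(\eta)=-1-\ord_v\eta,\qquad
\bar b=\sup_j\beta(\gamma_j).
\]
As $\gamma_0=\eta$, we have $\bar b\geq a$. Choose an integer $l$ with $lH\geq L+\frac12H$. Theorem \ref{thm:expansion} for $D=L$, together with Lemma \ref{lem:lattice}(1)(4), gives $\beta(\gamma_j)\leq lv(H)$ for all $j$. Hence $\bar b$ is finite.

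A nonzero $h\in H^0(X,\cO_X(mL))$ with $m>0$ defines an effective $\Q$-divisor $\Gamma_h=L+\frac1m\Div(h)$. It satisfies
\[
K_X+\Gamma_h\sim_\Q0\qquad\text{and}\qquad A(v;X,\Gamma_h)=-a-\frac{v(h)}m .
\]
We claim that $A(v;X,\Gamma_h)\geq0$ for some $h$. Suppose not, so that $-v(h)<ma$ for all such $h$. By Lemma \ref{lem:lattice}(1), for $i\geq1$, $j\geq0$ and $h\in H^0(X,\cO_X((p^i-1)L))$, we get
\begin{equation}\label{eq:strict}
\beta\big(C^i([h]\gamma_j)\big)\leq\frac{\bar b-v(h)}{p^i}<a+\frac{\bar b-a}{p^i}.
\end{equation}

Apply \eqref{eq:noerror} with $s=0$ to each of the forms $\gamma_0,\gamma_1,\dots$. The term of index zero is $h_0\eta$ with $h_0$ regular, so it has $\beta\leq a$. The other terms are bounded by \eqref{eq:strict}. Thus $\bar b\leq a+(\bar b-a)/p$, and so $\bar b=a$.

Now $\eta=C(F\gamma_1)$, and $F\gamma_1\in M_\infty(pL)$ because $F$ is dual to $V$. By \eqref{eq:noerror} with $s=1$, the form $\eta$ is a finite sum of terms $C^{j+1}([h_j]\gamma_j)$ with $h_j\in H^0(X,\cO_X((p^{j+1}-1)L))$. By \eqref{eq:strict}, each of them has $\beta<a$. This contradicts $\beta(\eta)=a$ and proves the claim.

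\medskip
\noindent\textbf{Step 3: several divisors.} For each $i$, choose $f_i$ with $A(v_i;X,\Gamma_{f_i})\geq0$. After taking powers, all the $f_i$ lie in the same $H^0(X,\cO_X(mL))$. The point $(f_1:\dots:f_r)\in\mathbb P^{r-1}(K)$ has a specialisation at each $v_i$. By graded prime avoidance, there is a homogeneous polynomial $\Phi$ over $k$, of positive degree, which vanishes at none of these specialisations. For $h=\Phi(f_1,\dots,f_r)$, we have
\[
v_i(h)=\deg\Phi\cdot\min_jv_i(f_j)\leq\deg\Phi\cdot v_i(f_i).
\]
So $A(v_i;X,\Gamma_h)\geq A(v_i;X,\Gamma_{f_i})\geq0$ for all $i$, and $\Gamma=\Gamma_h$ works.
\end{proof}

\end{document}
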